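\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title{Tree comparison implies analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite-dimensional complete length space whose finite subsets are finite flat or, more generally, which satisfies all tree comparisons. With no smoothness assumption we prove that

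(a) the regular points of $X$ form an open set, and this set is a real-analytic Riemannian manifold,

(b) this manifold has an entire Grauert tube,

(c) all cone angles in codimension two have the form $2\pi/k$.

The proof converts tree comparison into the hypothesis of Loewner's theorem on monotone matrix functions.

Closed manifolds with all tree comparisons satisfy the conjectures of Bott on rational ellipticity, of Gromov on Betti numbers and of Hopf on the Euler characteristic. We also show that tree comparisons characterize finite flatness among closed polyhedral spaces, spheres of revolution and Zoll spheres, and we list the spaces which occur.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and the main result.}
A finite metric space is \textit{finite flat} if it embeds into compact flat manifolds with distortion arbitrarily close to $1$. Zolotov \cite{Z} proved that one gets the same class from compact flat orbifolds, from quotients $\R^N/G$ by finite groups, from $2$-Wasserstein spaces over $\R^N$, and from quotients of compact connected Lie groups with bi-invariant metrics by compact groups of isometries. So a curved manifold, such as the round sphere, can have only finite flat finite subsets. We ask what this property says about a space.

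It has a synthetic consequence, introduced by Lebedeva, Petrunin and Zolotov \cite{LPZ}. A metric space $X$ \textit{satisfies all tree comparisons} if, whenever points $x_1,\dots,x_m\in X$ are placed at the vertices of a tree, there are points $z_1,\dots,z_m$ in a Hilbert space with
$$|z_i-z_j|\ge d(x_i,x_j)\quad\text{for all $i,j$, with equality on the edges.}$$
In $\R^N/G$ one finds the $z_i$ by lifting the edges one at a time. The property passes to subsets and to limits, so it holds if all finite subsets of $X$ are finite flat. It also holds for targets of submetries from Hilbert space.

For a complete length space, comparison for the tripod means nonnegative curvature in the sense of Alexandrov. For a smooth manifold, comparison for trees with at most two non-leaf vertices means convexity of the injectivity domains together with a form of the Ma--Trudinger--Wang condition \cite{LPZ}; see also \cite{Leb}. Conditions of this kind do not look rigid. The singular points of an Alexandrov space can be dense \cite{OS}, and every $C^4$-small perturbation of a round sphere has convex injectivity domains and satisfies the usual Ma--Trudinger--Wang condition \cite{FRV}. We show that the family of all trees behaves very differently.

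A point of an Alexandrov space is \textit{regular} if its tangent cone is Euclidean. A Riemannian manifold $M$, complete or not, has an \textit{entire Grauert tube} if the whole of $TM$ carries a complex structure for which the map
$$s+i\sigma\mapsto\sigma\dot\gamma(s)$$
is holomorphic for every geodesic $\gamma$; see \cite{LS,GS}.

\begin{theorem}\label{Main}
Let $X$ be a complete length space of Hausdorff dimension $n<\infty$ which satisfies all tree comparisons. Let $M\subset X$ be its dense convex set of regular points. Then the following holds.
\begin{enumerate}
\item $M$ is open, and it is a real-analytic Riemannian manifold.\label{An}
\item $M$ has an entire Grauert tube.\label{Tube}
\item For $x\in M$ the exponential map $\exp_x$ of $M$ is $1$-Lipschitz on its whole domain, also beyond the cut locus.\label{Short}
\item If a tangent cone of $X$ is the product of $\R^{n-2}$ and the cone over a circle of length $\alpha$, then $2\pi/\alpha$ is an integer.\label{Angle}
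\end{enumerate}
\end{theorem}

The main claims are (\ref{An}) and (\ref{Tube}). They apply, for example, to finite-dimensional closed geodesically convex subsets of the $2$-Wasserstein space over $\R^N$. They also apply to finite-dimensional Gromov--Hausdorff limits of the above quotients of Lie groups, with no bound on the dimensions of the groups. Singular points cannot be excluded, as orbifolds and convex bodies show.

The link with complex geometry is the next theorem. For a geodesic $\gamma$ put
$$P(t,s)=d_{(t-s)\dot\gamma(s)}\exp_{\gamma(s)}\colon T_{\gamma(s)}M\to T_{\gamma(t)}M.$$
For nearby points this is the mixed second derivative of $-\frac12d^2$.

\begin{theorem}\label{Crit}
Let $M$ be a $C^\infty$ Riemannian manifold. Suppose that every point has a neighborhood such that
\begin{equation}\label{Pos}
\sum_{j,k=1}^m\la P(t_j,t_k)w_k,w_j\ra\ge0
\end{equation}
for every geodesic $\gamma$ in this neighborhood, all times $t_1,\dots,t_m$ and all $w_j\in T_{\gamma(t_j)}M$. Then $M$ is real-analytic and has an entire Grauert tube. If $M$ is closed, the converse is also true.
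\end{theorem}

Several earlier results are close to ours. Lempert and Sz\H{o}ke \cite{LS} found that an entire tube produces, along each geodesic, a matrix function with positive imaginary part on the upper half-plane; we run this implication backwards. Lempert \cite{Lem} showed that a smooth complex structure of the above kind forces the metric to be analytic. We describe this structure by the geodesic flow at imaginary time, as Hall and Kirwin do \cite{HK}. Aguilar \cite{Ag} proved that entire tubes pass to quotients by free isometric actions, which gives (\ref{Tube}) for the smooth biquotients. Lytchak and Wilking \cite{LW} proved smoothness for bases of submetries defined on smooth finite-dimensional manifolds. As far as we know, the idea of recovering smoothness of a quotient from its curvature along geodesics is theirs. In Theorem \ref{Main} there is no group and no ambient manifold.

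\subsection{On the question about a synthetic definition.}
Zolotov \cite{Z} asked whether all tree comparisons imply finite flatness. For three classes of length spaces we can answer this and find all the examples. A polyhedral space is called \textit{closed} if it is connected and glued from finitely many Euclidean $n$-simplices, with each $(n-1)$-face lying in exactly two of them.

\begin{corollary}\label{Class}
Let $X$ be (a) a closed polyhedral space, (b) $S^2$ with a smooth metric of revolution, or (c) $S^n$ with a smooth Zoll metric. Then $X$ satisfies all tree comparisons if and only if all its finite subsets are finite flat. This happens exactly when, respectively,

(a) $X$ is a flat orbifold,

(b) the metric is a multiple of $dr^2+(c+\sin^{-2}r)^{-1}d\theta^2$ with $c\ge0$,

(c) $X$ is round.
\end{corollary}

\begin{proof}
For $c>0$ the metric in (b) is the quotient of $S^2\times S^1$ by the diagonal circle action, where $S^1$ has radius $c^{-1/2}$. So finite subsets of all the listed spaces are finite flat by \cite{Z}. Now let $X$ satisfy all tree comparisons.

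(a) We show by induction that the normal cone of a face of codimension $k$ is a quotient of $\R^k$ by a finite group. For $k\le1$ this is clear, and for $k=2$ it is Theorem \ref{Main}(\ref{Angle}). For $k\ge3$ the link is connected because $X$ is an Alexandrov space, and it is a compact spherical orbifold by the induction hypothesis. Such an orbifold of dimension $k-1\ge2$ is a finite quotient of $S^{k-1}$ \cite[\S13.3]{Rat}.

(b) Given Theorem \ref{Main}, this is Sz\H{o}ke's classification \cite{Sz}. Here is the argument. Scale the metric to be $dr^2+\phi(r)^2d\theta^2$ with $0\le r\le\pi$. As a Jacobi field along a closed meridian, $\phi$ extends to a periodic analytic function which is odd about each $k\pi$, with $\phi'(k\pi)=\pm1$. Apply Lemma \ref{Loewner} below, starting at a maximum of $\phi$. It shows that a primitive $F$ of $\phi^{-2}$ extends to the upper half-plane with $\IM F>0$. Thus $F$ is meromorphic on $\C$ and real on $\R$, and its poles are the points $k\pi$, with residue $-1$. The Nevanlinna representation gives
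$$\phi^{-2}=F'=c+\sum_{k\in\Z}(r-k\pi)^{-2}=c+\sin^{-2}r,\qquad c\ge0.$$

(c) An analytic Zoll sphere with an entire Grauert tube is round, by a theorem of Burns and Leung \cite{BL}.
\end{proof}

We do not prove a converse of Theorem \ref{Main}, and we do not settle Zolotov's question for general closed manifolds. A positive answer to the following would settle it.

\begin{Question}
Are all finite subsets of a closed manifold with an entire Grauert tube finite flat?
\end{Question}

\subsection{Application to the topology of nonnegative curvature.}
Three well-known conjectures concern a closed $n$-manifold of nonnegative curvature. If simply connected, it should be rationally elliptic (Bott). The sum of its rational Betti numbers should be at most $2^n$ (Gromov). Its Euler characteristic should be nonnegative (Hopf). All three hold once the tripod is replaced by arbitrary trees.

\begin{corollary}
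Let $X$ be a closed $n$-manifold with a continuous Riemannian metric which satisfies all tree comparisons. Then $X$ is isometric to a real-analytic Riemannian manifold, its geodesic flow has zero topological entropy, and
$$\dim H_*(X;\mathbb Q)\le2^n,\qquad\chi(X)\ge0.$$
If $X$ is simply connected, it is rationally elliptic.
\end{corollary}

For manifolds with entire Grauert tubes, ellipticity and $\chi\ge0$ are due to Chen \cite{Ch}. We use the same count of geodesics.

\begin{proof}
All points are regular, so $X=M$. Let $n_T(x,y)$ be the number of geodesics from $x$ to $y$ of length at most $T$. By Theorem \ref{Main}(\ref{Short}) we have $\|d\exp_x\|\le1$, and the area formula gives
$$\int_Xn_T(x,y)\,dy\le C T^n.$$
By Ma\~n\'e's formula the entropy vanishes. If $X$ is simply connected, Gromov's inequality shows that the Betti numbers of its loop space grow polynomially; see \cite{Pat} for both facts. Then $X$ is rationally elliptic, which implies both inequalities \cite{FHT}.

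In general the universal cover is isometric to $\R^k\times N$ with $N$ closed, and a finite cover of $X$ is diffeomorphic to $T^k\times N$ \cite{CG}. The bound $\|d\exp\|\le1$ holds on $N$, so the above applies to $N$. Both inequalities descend from $T^k\times N$ to $X$.
\end{proof}

\section{Preliminaries and notation}

Let $X$ be as in Theorem \ref{Main}. It is an Alexandrov space of nonnegative curvature \cite{LPZ}, and we use the following facts \cite{BGP,Pet}. The space $X$ is proper and its minimizing geodesics do not branch. The set $M$ is dense and convex, and each of its points has a neighborhood in $X$ homeomorphic to $\R^n$. We write $T_x$ for the tangent cone at $x$, and $D_x\subset T_x$ for the set of initial velocities of minimizing geodesics $[0,1]\to X$. Such a geodesic is determined by its initial velocity $\zeta$, and its endpoint is denoted by $\exp_x\zeta$. The cone over $D_x$ is dense in $T_x$.

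\begin{proposition}\label{Lift}
There are a closed subset $S$ of a Hilbert space $\HH$ and a $1$-Lipschitz map $\pi$ from $S$ onto $X$ such that for all $z\in S$ and $y\in X$ some point $z'\in\pi^{-1}(y)$ satisfies $|z-z'|=d(\pi(z),y)$.
\end{proposition}

We call $z'$ a \textit{lift of $y$ from $z$}.

\begin{proof}
By \cite[Theorem 1.6]{LPZ}, $X$ is the target of a submetry defined on a subset of a Hilbert space. Pass to ultrapowers. The subset becomes closed, distances to fibers become attained, and the proper space $X$ does not change.
\end{proof}

We need Nikolaev's regularity theorem, see \cite{BN}.

\begin{proposition}\label{Nik}
Let $Y$ be a locally compact length space with locally extendable geodesics, whose curvature in the sense of Alexandrov is locally bounded above and below. Then $Y$ is a Riemannian manifold. In harmonic coordinates its metric lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$, and its curvature tensor, computed almost everywhere by the usual formula, is locally bounded.
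\end{proposition}

We also need Loewner's theorem, see \cite{Sim}.

\begin{proposition}\label{LT}
Let $h\colon(-\delta,\delta)\to\R$ be a $C^1$ function with $h(0)=0$. Suppose that all matrices $\big(\frac{h(t_j)-h(t_k)}{t_j-t_k}\big)_{j,k}$, with $h'(t_j)$ on the diagonal, are positive semidefinite. Then
$$h(t)=\int\frac{t}{1-\lambda t}\,d\mu(\lambda)$$
for a positive measure $\mu$ on $[-1/\delta,1/\delta]$ of mass $h'(0)$.
\end{proposition}

We apply it to the Jacobi equation. Let $R(t)$, $|t|<\delta$, be a measurable family of symmetric $n\times n$ matrices with $\|R\|\le\delta^{-2}$. Let $A$, $B$ and $U(\cdot,s)$ be the matrix solutions of $J''+RJ=0$ with
$$A(0)=B'(0)=\partial_tU(s,s)=I,\qquad A'(0)=B(0)=U(s,s)=0.$$
Since $\|A-I\|\le\cosh1-1<1$, we can put $f=A^{-1}B$. If $R$ is the curvature operator along a geodesic of a smooth manifold, written in a parallel frame, then $P(t,s)=U(t,s)/(t-s)$. Put $\Omega=\C\setminus\{t\in\R:|t|\ge\delta\}$.

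\begin{lemma}\label{Loewner}
Suppose that the kernel $U(t,s)/(t-s)$ satisfies (\ref{Pos}). Then $f$ extends to a holomorphic function on $\Omega$ with values in symmetric matrices, and $\IM f(\tau)$ is positive definite for $\IM\tau>0$. On each compact set $K\subset\Omega$ it is bounded in terms of $n$, $\delta$ and $K$. Moreover, $\tr R$ agrees almost everywhere with an analytic function $\rho$, and $|\rho^{(j)}|\le C(n,\delta,j)$ on an interval $|t|<c(n,\delta)$.
\end{lemma}

\begin{proof}
The Wronskian identities $A^TA'=A'^TA$ and $A^TB'-A'^TB=I$ give $f'=(A^TA)^{-1}$. So $f$ is symmetric, and by comparing initial values
\begin{equation}\label{Prop}
U(t,s)=A(t)\big(f(t)-f(s)\big)A(s)^T.
\end{equation}
Fix $w\in\R^n$ and take $w_j=c_j(A(t_j)^T)^{-1}w$ with $c_j\in\R$ in (\ref{Pos}). We see that $h=\la fw,w\ra$ satisfies the hypothesis of Proposition \ref{LT}, with $h'(0)=|w|^2$. The integral formula and polarization give the claims about $f$.

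Put $Q=(f')^{-1}=A^TA$. Then $Q'=2A^TA'$, and almost everywhere $Q''=\frac12Q'Q^{-1}Q'-2A^TRA$. Hence
$$\tr R=\tr\big(\tfrac14(Q^{-1}Q')^2-\tfrac12Q^{-1}Q''\big)=:\rho.$$
Since $f'(0)=I$ and $f$ is bounded, $\|f'-I\|\le\frac12$ on a complex disc of radius depending only on $n$ and $\delta$. The Cauchy estimates finish the proof.
\end{proof}

\section{Proof of Theorem \ref{Crit}}

If $M$ is closed and has an entire tube, then $f$ extends to the upper half-plane with positive definite imaginary part \cite{LS}. By the Nevanlinna representation the kernel $(f(t)-f(s))/(t-s)$ is positive semidefinite, and (\ref{Prop}) gives (\ref{Pos}).

Now assume (\ref{Pos}). For $v\in TM$ let $\gamma_v$ be the geodesic with $\dot\gamma_v(0)=v$. Identify $T_v(TM)$ with the space of Jacobi fields along $\gamma_v$, and let $\omega$ be the canonical symplectic form of $TM\cong T^*M$. Let $v$ range over a small open set $W\subset TM$, over which we fix a smooth orthonormal frame of $M$. For small $\delta$, Lemma \ref{Loewner} gives functions $f_v$ on $\Omega$ for all $v\in W$. Put
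$$\LL_\tau(v)=\{J\in T_v(TM)\otimes\C:\ J(0)=-f_v(\tau)J'(0)\}.$$
This subspace is Lagrangian, because $f_v$ is symmetric. For real $t$ it consists of the Jacobi fields which vanish at $t$. By analytic continuation, $\LL_\tau$ does not depend on the frame or on $\delta$. So for non-real $\tau$ it is defined on all of $TM$.

\textit{Step 1: $f_v(\tau)$ is smooth on $W\times\Omega$.} It is smooth for real $\tau$. It is bounded uniformly in $v$ on compact subsets of $\Omega$, so it is continuous by Vitali's theorem. Take $\chi\in C_c^\infty(W)$, and let $F(\xi,\tau)$ be an entry of the Fourier transform of $\chi(v)f_v(\tau)$ with respect to $v$, in local coordinates. It is holomorphic in $\tau$ and locally bounded uniformly in $\xi$. On $[-\delta/2,\delta/2]$ it is $O(|\xi|^{-k})$ for every $k$.

By the two-constants theorem, for each compact $K\subset\Omega$ there is $\theta>0$, independent of $k$, such that $F=O(|\xi|^{-k\theta})$ on $K$. As $k$ is arbitrary, all $v$-derivatives of $\chi f$ exist, and they are continuous and holomorphic in $\tau$.

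\textit{Step 2: The complex structure.} Let $Y_1(\tau),\dots,Y_n(\tau)$ be the sections of $\LL_\tau$ over $W$ whose components $J'(0)$ form the chosen frame. For real $t$ the distribution $\LL_t$ is tangent to the fibers of $v\mapsto\gamma_v(t)$. So
$$\omega([Y_a,Y_b],Y_c)=0$$
for real $\tau$. By Step 1 this holds for all $\tau\in\Omega$. Since $\LL_\tau$ is Lagrangian, it is involutive. Moreover $\overline{\LL_i}=\LL_{-i}$, and $\LL_i\cap\LL_{-i}=0$ because $\IM f_v(i)$ is invertible. By the Newlander--Nirenberg theorem, $\LL_i$ is the $(0,1)$-tangent bundle of a complex structure on $TM$.

The Jacobi field $t\mapsto(t-\tau)\dot\gamma_v(t)$ lies in $\LL_\tau$ for real $\tau$, hence also for $\tau=i$. Thus $(1+it)\dot\gamma_v(t)\in\LL_i$. At a point $v=\sigma\dot\gamma(s)$ with $\sigma\ne0$, this field is the image of $\sigma(\partial_s+i\partial_\sigma)$ under $s+i\sigma\mapsto\sigma\dot\gamma(s)$. So this map is holomorphic, and the tube is entire.

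\textit{Step 3: Analyticity.} The map $v\mapsto-v$ takes $\LL_\tau$ to $\LL_{-\tau}$, first for real $\tau$ and then for all $\tau$. So it is an antiholomorphic involution, and its fixed set is $M$. Near a point $x_0\in M$ we can therefore choose holomorphic coordinates $z^a$ whose restrictions to $M$ are real coordinates. Such charts form an analytic atlas of $M$.

For $v$ near the zero vector at $x_0$, and for $\tau=s+i\sigma$ with $|\tau|<2$, put
$$z^a_\tau(v)=z^a(\sigma\dot\gamma_v(s)),\qquad G^{ab}_\tau=\{z^a_\tau,\partial_\tau z^b_\tau\},$$
where the braces denote the Poisson bracket in $v$. These functions are smooth, they are holomorphic in $\tau$, and $z^a_i=z^a$. The geodesic flow preserves the bracket, so for real $t$
$$\{z^a_t,z^b_t\}=0,\qquad G^{ab}_t(v)=g^{ab}(\gamma_v(t)),\qquad\{G^{ab}_t,z^c_t\}=0.$$
The first and third identities persist at $\tau=i$. By the first, the Hamiltonian vector fields of the $z^c$ span $\LL_i$. By the third, $G^{ab}_i$ is therefore holomorphic. At the zero vector over $x$ we have $G^{ab}_t=g^{ab}(x)$ for all real $t$, and so $G^{ab}_i|_M=g^{ab}$. Hence $g$ is analytic. \qed

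\section{Proof of Theorem \ref{Main}}

We may assume that $n\ge2$. Fix $\pi\colon S\to X$ as in Proposition \ref{Lift}. In Steps 1--3 we obtain (\ref{Pos}) with no smoothness at hand. In Steps 4--6 we use it to prove that $M$ is smooth, so that Theorem \ref{Crit} applies.

\textit{Step 1: Horizontal spaces.}

\begin{lemma}\label{Hor}
Let $x\in M$ and $z\in\pi^{-1}(x)$. For $\zeta\in D_x$ there is a unique $a\in\HH$ such that $z+sa$ is a lift of $\exp_x(s\zeta)$ from $z$ for all $s\in[0,1]$. The map $\zeta\mapsto a$ extends to a linear isometric embedding $\iota_z\colon T_x\to\HH$.
\end{lemma}

\begin{proof}
Let $\zeta\ne0$ and $0<s\le1$. Denote by $L_s(\zeta)$ the set of those $a$ for which $z+sa$ is a lift of $\exp_x(s\zeta)$ from $z$. It is closed and nonempty, and its elements have norm $|\zeta|$.

Let $a\in L_s(\zeta)$ and $s<s'\le1$. Lift $\exp_x(s'\zeta)$ from $z+sa$ to a point $z'$. Since $|z'-z|\ge s'|\zeta|$, the triangle inequality forces $z'=z+s'a$. So $L_s(\zeta)\subset L_{s'}(\zeta)$.

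For $a\in L_s(\zeta)$ and $a'\in L_s(\zeta')$ we have $s|a-a'|\ge d(\exp_xs\zeta,\exp_xs\zeta')$. Therefore
\begin{equation}\label{Obt}
\la a,a'\ra\le\la\zeta,\zeta'\ra+o(1)\quad\text{as }s\to0.
\end{equation}
The direction of $\zeta'$ can be chosen arbitrarily close to that of $-\zeta$. Hence the diameter of $L_s(\zeta)$ tends to $0$, and $\bigcap_sL_s(\zeta)$ is a single point $\iota_z\zeta$.

The map $\iota_z$ extends by homogeneity to the cone over $D_x$. It preserves norms, and $\la\iota_z\zeta,\iota_z\zeta'\ra\le\la\zeta,\zeta'\ra$ by (\ref{Obt}). Consequently $\zeta_j\to-\zeta$ implies $\iota_z\zeta_j\to-\iota_z\zeta$, and applying the inequality to $\zeta_j$ and $\zeta'$ gives the reverse inequality. So $\iota_z$ preserves inner products on a dense subset of $T_x$.
\end{proof}

\textit{Step 2: Geodesics near a regular point.}

\begin{lemma}\label{Inj}
For $p\in M$ there is $r>0$ with the following properties.

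(i) Every minimizing geodesic which starts in $B(p,3r)$ and is shorter than $2r$ extends to a minimizing geodesic of length $2r$ with the same starting point.

(ii) Every $x\in B(p,r)$ is regular, and $\exp_x$ is a bi-Lipschitz bijection from $B(0,3r)\subset T_x$ onto $B(x,3r)$. For each unit $w\in T_x$ the curve $\exp_x(tw)$, $|t|\le r$, is minimizing.
\end{lemma}

\begin{proof}
Fix a small $\ee=\ee(n)>0$. Since $T_p$ is Euclidean, for all small $\ell$ there are points $a_1,b_1,\dots,a_n,b_n$ at distance $\ell$ from $p$ with
$$d(a_j,b_j)\ge(2-\ee^2)\ell,\qquad d(a_j,a_k),\,d(a_j,b_k)\ge(\sqrt2-\ee)\ell\quad(j\ne k).$$
Put $r=\ee^2\ell$. We may assume that $B(p,6r)$ is a topological $n$-manifold.

Let $x\in B(p,3r)$ be regular, let $z\in\pi^{-1}(x)$, and let $\tilde b_j$ be a lift of $b_j$ from $z$. For $z'\in S\cap B(z,3r)$ choose a lift $\tilde a_j(z')$ of $a_j$ from $z'$, and let $e_j(z')$ be the unit vector pointing from $z'$ to it. By Lemma \ref{Hor} we may take $e_j:=e_j(z)$ in $\iota_zT_x$.

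The points $\tilde a_j(z')$ and $\tilde b_j$ lie within $\ell+9r$ of $z$, and they are at least $(2-\ee^2)\ell$ apart. The parallelogram identity gives
$$e_j(z')=(z-\tilde b_j)/\ell+O(\ee)=e_j+O(\ee).$$
The other two distance bounds now give $\la e_j,e_k\ra=O(\ee)$ for $j\ne k$.

Put $h_j=d(a_j,\pi(\cdot))$. For $z',z''\in S\cap B(z,3r)$ we have
$$h_j(z'')\le|z''-\tilde a_j(z')|\le h_j(z')-\la e_j(z'),z''-z'\ra+|z''-z'|^2/\ell.$$
Exchanging $z'$ and $z''$, we conclude that
$$h_j(z')-h_j(z'')=\la e_j,z''-z'\ra+O(\ee)|z''-z'|.$$
Take $z'=z+\iota_z\zeta'$ and $z''=z+\iota_z\zeta''$, where $\zeta',\zeta''\in D_x\cap B(0,3r)$. The $e_j$ form an almost orthonormal basis of $\iota_zT_x$, so
$$\frac{|\zeta'-\zeta''|}{2\sqrt n}\le d(\exp_x\zeta',\exp_x\zeta'')\le|\zeta'-\zeta''|.$$
Thus $\exp_x$ is a bi-Lipschitz bijection from $D_x\cap B(0,3r)$ onto $B(x,3r)$. The set $D_x\cap B(0,3r)$ is open by invariance of domain, and it is closed in $B(0,3r)$ because $X$ is complete. So it is the whole ball. In particular (i) holds for geodesics which start at regular points.

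Now let $x\in B(p,3r)$ be arbitrary and let $0<d(x,y)<2r$. Approximating $x$ by regular points, we get a minimizing geodesic of length $2r$ which starts at $x$ and has $y$ in its interior. Since geodesics do not branch, it contains every minimizing geodesic from $x$ to $y$. This proves (i).

Finally let $x\in B(p,r)$. Applying (i) forwards and then backwards, we see that every geodesic direction at $x$ belongs to a minimizing geodesic of length $2r$ with midpoint $x$. So the lines through the vertex of $T_x$ are dense, and $T_x$ is Euclidean by the splitting theorem. This proves (ii).
\end{proof}

In particular $M$ is open. From now on $p$ and $r$ are as in Lemma \ref{Inj}.

\textit{Step 3: The exponential map and its differential.} Let $\gamma$ be a locally minimizing geodesic in $M$, and let $\pi(z)=\gamma(0)$. Put $z_t=z+t\,\iota_z\dot\gamma(0)$. We claim that
\begin{equation}\label{Line}
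z_t\in S,\qquad\pi(z_t)=\gamma(t),\qquad\iota_{z_t}\dot\gamma(t)=\iota_z\dot\gamma(0).
\end{equation}
If $\gamma$ minimizes between $0$ and $t$, the first two claims are Lemma \ref{Hor}. The third follows from the uniqueness in that lemma, applied to the segment from $z_t$ back to $z$. In general we subdivide $\gamma$.

So $\exp_x\zeta=\pi(z+\iota_z\zeta)$ on the whole domain of the exponential map of $M$, where $x=\pi(z)$. This proves (\ref{Short}).

It also proves (\ref{Angle}). The cone over the circle of length $\alpha$ satisfies all tree comparisons, being a subset of a limit of rescalings of $X$. So (\ref{Short}) applies to it. Start at distance $1$ from the vertex, and follow for time $2$ two unit speed geodesics which pass the vertex on opposite sides. As their initial directions tend to that of the vertex, their endpoints tend to the points at distance $1$ from the vertex with angular coordinates $\pi$ and $-\pi$. By (\ref{Short}) these points coincide, so $2\pi\in\alpha\Z$.

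\begin{lemma}\label{Diff}
Let $x=\pi(z)\in B(p,r/4)$ and $|\zeta|<r/4$. Put $x'=\exp_x\zeta$, $z'=z+\iota_z\zeta$ and $P=\iota_{z'}^*\iota_z$. Then
\begin{equation}\label{D1}
\big|\exp_{x'}^{-1}\exp_x(\zeta+w)-Pw\big|\le|w|^2/r
\end{equation}
for all small $w\in T_x$. If $w^\perp$ is the component of $w$ orthogonal to $\zeta$, then
\begin{equation}\label{D2}
|Pw|^2\ge|w|^2-4r^{-2}|\zeta|^2|w^\perp|^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\exp_x(\zeta+w)=\exp_{x'}\xi$, so that $|\xi|\le|w|$. This point is the image under $\pi$ of both $z'+\iota_zw$ and $z'+\iota_{z'}\xi$. For $\eta\in T_{x'}$ with $|\eta|=r$ we get
\begin{align*}
2r=d(\exp_{x'}\eta,\exp_{x'}(-\eta))&\le|\iota_{z'}\eta-\iota_zw|+|\eta+\xi|\\
&\le2r+\big(\la\xi-Pw,\eta\ra+|w|^2\big)/r.
\end{align*}
Since $\eta$ is arbitrary, (\ref{D1}) follows.

Next let $|w|=1$ and $y=\exp_x(rw)$. Let $w'\in T_{x'}$ be the unit vector pointing to $y$. Put $e=\iota_zw$, $e'=\iota_{z'}w'$ and $s=r/2$. By Lemma \ref{Inj}(i), the $1$-Lipschitz function $h=d(y,\pi(\cdot))$ decreases with unit speed along $z+te$ and along $z'+te'$ for $|t|\le s$. With $\Delta=h(z)-h(z')$ this gives
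$$|2s+\Delta|\le|z-z'-s(e+e')|,\qquad|2s-\Delta|\le|z'-z-s(e+e')|.$$
Adding the squares, we get $8s^2\le2|\zeta|^2+2s^2|e+e'|^2$, that is, $|e-e'|\le2|\zeta|/r$. Also $\iota_z\zeta\in\iota_{z'}T_{x'}$ by (\ref{Line}). So for every $w$ the distance from $\iota_zw$ to $\iota_{z'}T_{x'}$ is at most $2|\zeta||w^\perp|/r$. This is (\ref{D2}).
\end{proof}

By (\ref{Line}) and (\ref{D1}), along a geodesic near $p$ the differential of the exponential map exists and equals $P(t,s)=\iota_{z_t}^*\iota_{z_s}$. Hence
\begin{equation}\label{Gram}
\sum_{j,k}\la P(t_j,t_k)w_k,w_j\ra=\Big|\sum_j\iota_{z_{t_j}}w_j\Big|^2\ge0.
\end{equation}

\textit{Step 4: An upper curvature bound.} Put $\kappa=16/r^2$. For $x\in B(p,r/4)$ identify $T_x$ with a tangent space of the $n$-sphere of curvature $\kappa$, and let $E$ be the exponential map of this sphere. Since $\sin^2t\le t^2(1-t^2/4)$ for $|t|\le1$, for $|\zeta|<r/4$ we have
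$$|d_\zeta E(w)|^2\le|w|^2-\tfrac\kappa4|\zeta|^2|w^\perp|^2\le|Pw|^2.$$
A Lipschitz curve in $B(x,r/4)$ has the form $\exp_x\zeta(s)$ with $\zeta$ Lipschitz, and by (\ref{D1}) its speed is $|P\zeta'(s)|$ almost everywhere. So $E\circ\exp_x^{-1}$ does not increase lengths.

Apply this to the side opposite $x$ in a small triangle near $p$. We see that each angle of the triangle is at most its comparison angle in curvature $\kappa$. Thus the curvature of $M$ is locally bounded above, and Proposition \ref{Nik} applies.

\textit{Step 5: The Jacobi equation holds along almost every geodesic.} Work in a harmonic chart around $p$, and let $g_\ee$ be the mollifications of the metric $g$. They converge to $g$ in $W^{2,q}$ and in $C^1$. The components of the $(0,4)$ curvature tensor are constant linear combinations of second derivatives of the metric, plus continuous functions of the metric and its first derivatives. So the curvature tensors of the $g_\ee$ are uniformly bounded, and they converge in $L^1$ to that of $g$.

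The curvature bound excludes nearby conjugate points for $g_\ee$, and the bound on the Christoffel symbols excludes short geodesic loops. Hence $g_\ee$-geodesics near $p$ minimize up to a length independent of $\ee$. Their limits minimize for $g$ and solve its geodesic equation. Conversely, a short geodesic of $g$ is such a limit, because it is the only minimizer between its ends. So the tangent cones are the tangent spaces of the chart. Since a geodesic is determined by its initial velocity, the geodesic flows $\Phi^\ee_t$ converge uniformly to the geodesic flow $\Phi_t$ of $g$. In particular $\Phi_t$ preserves the Liouville measure $dm=\det g\,dx\,dv$.

Let $v$ range over vectors of length less than $1$ based near $p$, and let $|t|<\delta$ with $\delta$ small. Denote by $R^\ee_v(t)$ and $R_v(t)$ the curvature operators along the geodesics with initial velocity $v$, in parallel frames. These frames converge uniformly. We have $R^\ee\to R$ in $L^1(dm\,dt)$: approximate the curvature tensor of $g$ in $L^1$ by a continuous tensor, and use that the flows converge and preserve their Liouville measures. After passing to a subsequence, the solutions $U^\ee_v(t,s)$ of the Jacobi equation converge boundedly to $U_v(t,s)$ for almost every $v$.

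For fixed $t$, the matrix $U^\ee_v(t,0)$ is the derivative of $v\mapsto\exp^\ee(tv)$ along the fibers of the tangent bundle. So $U_v(t,0)$ is the corresponding distributional derivative of $v\mapsto\exp(tv)$. This map is Lipschitz on each fiber, and by (\ref{D1}) its derivative is $tP(t,0)$. Using the invariance of $m$, we conclude that for almost every $v$
$$U_v(t,s)=(t-s)P(t,s)\quad\text{for all rational $s,t$.}$$
By (\ref{Gram}) and continuity, Lemma \ref{Loewner} applies to $R_v$ for almost every $v$. So $t\mapsto\Ric(\Phi_tv,\Phi_tv)$ agrees almost everywhere with an analytic function $\rho_v$. Each derivative of $\rho_v$ is bounded near $t=0$, uniformly in $v$.

\textit{Step 6: Smoothness.} Put $T_j(v)=\rho_v^{(j)}(0)$. These are bounded measurable functions. For each small $t$ we have $T_j(\Phi_tv)=\rho_v^{(j)}(t)$ for almost every $v$. In particular $T_0(v)=\Ric(v,v)$ almost everywhere.

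For a compactly supported $C^1$ function $\chi$, differentiate the identity $\int(T_j\circ\Phi_t)\chi\,dm=\int T_j\,(\chi\circ\Phi_{-t})\,dm$ at $t=0$. The geodesic spray is divergence free with respect to $m$, so we obtain
\begin{equation}\label{Sys}
v^a\frac{\partial T_j}{\partial x^a}=T_{j+1}+\Gamma^c_{ab}v^av^b\frac{\partial T_j}{\partial v^c}
\end{equation}
in the sense of distributions. By induction on $j$, (\ref{Sys}) shows that $T_j$ is a homogeneous polynomial of degree $j+2$ in $v$. Its coefficients are bounded functions of $x$, because $T_j$ is bounded.

On such polynomials, $v^a\partial/\partial x^a$ is an operator with constant coefficients. Its symbol at $\xi\ne0$ is multiplication by $\xi_av^a$, which is injective. By elliptic regularity, if the left side of (\ref{Sys}) has coefficients in $W^{k,q}_{\rm loc}$ with $1<q<\infty$, then $T_j$ has coefficients in $W^{k+1,q}_{\rm loc}$.

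We claim that for every $k\ge0$ and every $1<q<\infty$
$$g\in W^{k+2,q}_{\rm loc}\quad\text{and}\quad T_j\in W^{k,q}_{\rm loc}\ \text{ for all $j$.}$$
This holds for $k=0$. Suppose that it holds for $k$. The right side of (\ref{Sys}) lies in $W^{k,q}_{\rm loc}$, so all $T_j$, and in particular $\Ric$, lie in $W^{k+1,q}_{\rm loc}$. In harmonic coordinates
$$g^{ab}\partial_a\partial_bg_{cd}=-2\Ric_{cd}+N_{cd}(g,\partial g),$$
where $N$ is smooth in its arguments. The right side lies in $W^{k+1,q}_{\rm loc}$ and the coefficients are $C^{k+1}$. So $g\in W^{k+3,q}_{\rm loc}$ by \cite[Theorem 9.19]{GT}, and the claim follows.

Thus $M$ is a $C^\infty$ Riemannian manifold. Its Riemannian distance is $d$, because $M$ is convex. By (\ref{Gram}) it satisfies the hypothesis of Theorem \ref{Crit}, which gives (\ref{An}) and (\ref{Tube}). \qed

\end{document}
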